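\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Families of congruences between elliptic curves and the Kani--Schanz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Elliptic curves, Galois representations, Frey--Mazur conjecture, Hecke correspondences}

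\begin{abstract}
We show that for every prime $p\ge67$, any mod~$p$ congruence between non-isotrivial elliptic curves over a curve of genus $0$ or $1$ in characteristic zero comes from an isogeny. Equivalently, the only rational or elliptic curves on the modular diagonal quotient surfaces of level~$p$ are Hecke curves. Kani and Schanz conjectured this for $p\ge23$, so their conjecture holds with at most ten exceptional primes.

Assuming the weak Bombieri--Lang conjecture, of which proofs have recently been announced, we deduce that over any number field only finitely many pairs of $j$-invariants belong to non-isogenous curves which are congruent modulo some prime $p\ge67$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and let $E$ and $E'$ be elliptic curves over a field $K$ of characteristic zero. We call $E$ and $E'$ \emph{$p$-congruent} if there is an isomorphism of Galois modules $\phi:E[p]\to E'[p]$. Such a map raises the Weil pairing to a power $\delta\in\F_p^*$, and it is \emph{symplectic} if $\delta$ is a square and \emph{anti-symplectic} if not. We call $\phi$ \emph{trivial} if it is induced by an isogeny $E\to E'$ defined over~$K$.

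The Frey--Mazur conjecture predicts that $p$-congruent curves over $\Q$ are isogenous once $p$ is large, and its strong form asks for this as soon as $p>17$. Cremona and Freitas \cite{CF} verified the strong form for conductors up to $500\,000$. For small primes, non-trivial congruences are abundant because they occur in families: Fisher \cite{Fi} found examples over $\Q(t)$ for $p$ as large as~$13$. A family over a curve of genus $0$ or $1$ gives infinitely many congruences over a suitable number field. It is therefore a basic problem to find where such families stop.

Darmon \cite{Da} conjectured that there is an absolute bound above which each number field has only finitely many non-isogenous congruent pairs, up to twist. Kani and Schanz \cite{KS} proposed that all primes $p\ge23$ lie above this bound. The geometric form of their conjecture says that there are no non-trivial families of genus at most~$1$ for $p\ge23$.

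This paper has two aims:
\begin{itemize}
\item[(i)] to prove the geometric conjecture for all $p\ge67$, for both symplectic types;
\item[(ii)] to deduce the arithmetic conjecture, in the same range, from the weak Bombieri--Lang conjecture.
\end{itemize}
The first aim is achieved unconditionally by the following result.

\begin{theorem}\label{T:main}
Let $p\ge67$ be prime. Let $B$ be a smooth projective geometrically connected curve of genus $0$ or $1$ over a field $k$ of characteristic zero. Let $E$ and $E'$ be elliptic curves over $k(B)$, with $E$ non-isotrivial. Then every isomorphism of Galois modules $E[p]\to E'[p]$ is trivial.
\end{theorem}

For the second, recall that the \emph{weak Bombieri--Lang conjecture} asserts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense. Proofs were announced in December 2026 by Alp\"oge and a collaborator (see \cite[\S1.4]{Tu}) and by OpenAI \cite{OAI}, and an independent check of their formalisations is reported in \cite[\S1]{BMV}. As these announcements are so recent, we keep the conjecture as an explicit hypothesis.

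\begin{theorem}\label{T:arith}
Assume the weak Bombieri--Lang conjecture, and let $K$ be a number field. Consider the pairs $(j(E),j(E'))$, where $E/K$ and $E'/K$ are $p$-congruent for some prime $p\ge67$ but are not $K$-isogenous.
\begin{enumerate}
\item There are only finitely many such pairs.
\item The number of them for which $E$ and $E'$ are not $\Kbar$-isogenous is bounded in terms of $[K:\Q]$ alone.
\end{enumerate}
\end{theorem}

We fall short of the full Kani--Schanz conjecture: the ten primes from $23$ to $61$ remain open. Also, the proof of Theorem~\ref{T:arith} gives no way to list the exceptional pairs.

\subsection{Modular parametrizations}\label{S:param}
Let $p\ge7$, put $G=\PGL_2(\F_p)$, and let $M$ divide~$6$. Let $X_M/\Q$ be the compactified coarse moduli curve of triples $(A,Q,\beta)$, where $A$ is an elliptic curve, $Q\subset A$ is a subgroup of order~$M$, and $\beta$ is a basis of $A[p]$ up to scalars. The group $G$ acts on $X_M$ over $\Q$, with quotient $X_0(M)$. Over $\C$ the curve $X_M$ has two components, according to the square class of the Weil pairing of~$\beta$. Each is the modular curve of $\Gamma(p)\cap\Gamma_0(M)$ and has stabiliser $\PSL_2(\F_p)$.

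Write $X_M\times X_M=Y^+\sqcup Y^-$, where $Y^+$ consists of the pairs of points on the same component. We call $Y^+$ and $Y^-$ the \emph{halves}. Each is defined over $\Q$ and has two geometric components. For $M=1$, the quotients $Z^\pm(p)=Y^\pm/G$ by the diagonal action are the \emph{modular diagonal quotient surfaces} of \cite{He,KS}. A symplectic congruence over $K$ gives a $K$-point of $Z^+(p)$, and an anti-symplectic one gives a $K$-point of $Z^-(p)$. The two $j$-invariants define a finite map $(j,j'):Z^\pm(p)\to\PP^1\times\PP^1$.

For each $m$ prime to $p$, the congruences induced by cyclic $m$-isogenies trace out a \emph{Hecke curve} birational to $X_0(m)$. In this language our main result reads as follows.

\begin{theorem}\label{T:surface}
For every prime $p\ge67$, every irreducible complex curve of geometric genus at most $1$ on $Z^+(p)$ or $Z^-(p)$ is a Hecke curve.
\end{theorem}

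\subsection{Earlier work and the method}
Bakker and Tsimerman \cite{BT} proved the Frey--Mazur conjecture over complex function fields of bounded gonality, using hyperbolic volume estimates. Their theorem gives Theorem~\ref{T:surface} for all sufficiently large~$p$, but they give no numerical bound. Sajadi \cite{Sa} has recently proved a Frey--Mazur theorem for semistable curves over function fields.

Our proof uses intersection theory. A family of congruences gives a $G$-invariant curve on $X_M\times X_M$. We add its Galois conjugates, and then apply a Hecke correspondence to either the first or the second factor. In Section~\ref{S:hecke} we show that the two resulting divisors are homologous, so that the Hodge index theorem bounds their intersection number from above, and that they have no common component. In Section~\ref{S:local} we show that the bad fibres of the family force them to meet at fixed points of~$G$. Over a base of genus at most $1$ there must be many bad fibres, and in Section~\ref{S:proof} we find that the two bounds are incompatible for $p\ge67$. Section~\ref{S:FM} contains the proof of Theorem~\ref{T:arith}.

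Several ingredients come from elsewhere. Edixhoven \cite{Ed} intersected a curve with its Hecke translate in his work on the Andr\'e--Oort conjecture. The use of Schwarzian derivatives to control isogeny classes goes back to Buium; see also \cite{FS}. The fixed points of $G$ and the corresponding quotient singularities were studied in \cite{He,KS}. Proposition~\ref{P:large} adapts the argument by which \c{T}urca\c{s} \cite{Tu} deduced Serre's uniformity conjecture from Bombieri--Lang.

\subsection{Notation}
We write $\Phi_m$ for the classical modular polynomial of level~$m$. The degree of $X_0(M)\to X(1)$ is denoted by $\psi$, and the number of cusps of $X_0(M)$ by~$c$. Thus $(\psi,c)=(1,1),(3,2),(4,2),(12,4)$ for $M=1,2,3,6$.

For a prime $\ell\nmid Mp$, we write $T_\ell$ for the Hecke correspondence on $X_M$. It has degree $\ell+1$ and commutes with~$G$. It equals its own transpose, because bases are taken up to scalars. We write $k_2(\ell)$ and $k_3(\ell)$ for the numbers of ideals of norm $\ell$ in $\Z[i]$ and $\Z[\zeta_3]$ respectively. In particular
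\[
k_2(2)=k_3(3)=1,\qquad k_2(13)=k_3(13)=2 .
\]
In Sections~\ref{S:hecke} and~\ref{S:local} we write $X$ for $X_M$ and work over~$\C$ unless otherwise stated.

\section{Hecke translates of a family of congruences}\label{S:hecke}

In this section we attach two divisors on $X\times X$ to a family of congruences, and bound their intersection number from above.

\subsection{Families and their ramification}
A \emph{family of level $M$} consists of a smooth connected projective curve $B$, a possibly disconnected branched $G$-cover $\widetilde B\to B$, and two finite $G$-equivariant maps $f,f':\widetilde B\to X$. We denote their degrees by $d,d'$, and the induced maps $B\to X(1)$ by $j,j'$. The family is \emph{modular} if $\Phi_m(j,j')=0$ for some~$m$. A prime $\ell\nmid Mp$ is \emph{good} if at least one of $j,j'$ does not factor through $X_0(\ell)$.

A non-trivial stabiliser of a point of $X$ has order $2$ or $3$ (above an elliptic point of $X_0(M)$) or $p$ (above a cusp), and it acts faithfully on the tangent line. For $b\in B$ choose $\tilde b\in\widetilde B$ above~$b$. Let $e_b$ be the order of its stabiliser, and let $a_b,a'_b$ be the ramification indices of $f,f'$ at~$\tilde b$. If $e_b>1$, then $\tilde b$, $f(\tilde b)$ and $f'(\tilde b)$ all have the same stabiliser, $e_b\in\{2,3,p\}$, and $a_ba'_b$ is prime to~$e_b$. For $e\in\{2,3,p\}$ set
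\[
\chi_e=\sum_{b\,:\,e_b=e}\max\Bigl(0,\;1-\frac{a_b+a'_b}{2e}\Bigr).
\]
We also set
\begin{equation}\label{E:t}
t=2\psi\sqrt{\frac{dd'}{|G|}},\qquad
\Theta(p)=\Bigl(\frac16-\frac1p\Bigr)\frac{\sqrt{|G|}}2=\frac{p-6}{12}\sqrt{p-\frac1p}.
\end{equation}

\begin{lemma}\label{L:RH}
If $B$ has genus at most $1$, then $\Theta(p)\,t\le\chi_2+\chi_3+\chi_p$.
\end{lemma}
\begin{proof}
The canonical divisor of $X$ has total degree $|G|(\psi/6-c/p)$. Apply the Riemann--Hurwitz formula to $\widetilde B\to B$ and to~$f$, and divide by $|G|$. This gives
\[
2g(B)-2+\sum_b\Bigl(1-\frac1{e_b}\Bigr)=d\Bigl(\frac\psi6-\frac cp\Bigr)+\sum_b\frac{a_b-1}{e_b}.
\]
Since $g(B)\le1$ and $c\le\psi$, we obtain $d\psi(1/6-1/p)\le\sum_{e_b>1}(1-a_b/e_b)$. Average this with the same inequality for $f'$, and use $(d+d')/2\ge\sqrt{dd'}$.
\end{proof}

\subsection{Two homologous divisors}
Let $J=\operatorname{Pic}^0(X)$, an abelian variety over~$\Q$. All its complex endomorphisms are defined over some finite Galois extension $L/\Q$. Choose $\sigma_1,\dots,\sigma_n\in\Aut(\C)$ which restrict to the $n$ elements of $\Gal(L/\Q)$.

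Conjugating our family by $\sigma_i$ gives a family $(B_i,\widetilde B_i,f_i,f_i')$. It has the same degrees, ramification data and good primes, and it is modular only if the original family is. Put
\[
C=\sum_{i=1}^n(f_i,f_i')_*\widetilde B_i,\qquad
D=(T_\ell\times1)_*C,\qquad D'=(1\times T_\ell)_*C,
\]
where $\ell\nmid Mp$ is prime. These are effective $G$-invariant divisors on $X\times X$.

\begin{proposition}\label{P:hodge}
The divisors $D$ and $D'$ are supported on one and the same half, and
\[
\frac{D\cdot D'}{n^2|G|}\le\Bigl(\frac{(\ell+1)t}{\psi}\Bigr)^2 .
\]
\end{proposition}
\begin{proof}
The group $G$ permutes the components of $\widetilde B$ transitively, and the halves are defined over~$\Q$. So $C$ lies on a single half. The correspondence $T_\ell$ preserves or exchanges the components of $X$, according as $\ell$ is or is not a square mod~$p$. Hence $D$ and $D'$ lie on the same half. On each of its two components they both have bidegree $((\ell+1)nd,\,(\ell+1)nd')$.

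By construction, the endomorphism $\gamma$ of $J$ induced by $C$ is defined over~$\Q$. Its reduction mod~$\ell$ therefore commutes with the Frobenius endomorphism $\pi$, and so with $\ell\pi^{-1}$. The Eichler--Shimura relation \cite[\S4]{De} says that $T_\ell$ reduces to $\pi+\ell\pi^{-1}$, as the diamond operators are trivial on~$X$. Reduction is injective on endomorphisms, so $\gamma T_\ell=T_\ell\gamma$.

These two products are the endomorphisms induced by $D$ and~$D'$. By the K\"unneth formula, $D$ and $D'$ are homologous. The Hodge index theorem, applied on each of the two components, now gives
\[
D\cdot D'=D^2\le4(\ell+1)^2n^2dd'. \qedhere
\]
\end{proof}

\subsection{Absence of common components}
Let $\Omega$ be an algebraic closure of $\C(B)$. A \emph{generic point} will mean a point of some $B_i(\Omega)$ which is not defined over~$\C$. Two generic points $b,\hat b$ are \emph{isogenous} if $j(b),j(\hat b)$ are the invariants of isogenous curves, and so are $j'(b),j'(\hat b)$.

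\begin{lemma}\label{L:finite}
If the family is not modular, then each isogeny class of generic points is finite.
\end{lemma}
\begin{proof}
For non-constant local holomorphic functions $x,y$ on a curve, let $[x,y]=\{x,y\}\,dy^2$, where $\{x,y\}$ is the Schwarzian derivative. We have $[x,z]=[x,y]+[y,z]$, and $[x,y]=0$ exactly when $x$ is a M\"obius transform of~$y$.

Locally on $B$, let $\tau,\tau'$ be period ratios corresponding to $j,j'$. Their monodromy groups have finite index in $\PSL_2(\Z)$. It is classical that $\{\tau,j\}$ is a rational function of~$j$. Hence
\[
\omega=[\tau',\tau]=[\tau',j']+[j',j]-[\tau,j]
\]
is a rational quadratic differential on~$B$.

Suppose that $\omega=0$. Then $\tau'=g\tau$ for some $g\in\PGL_2(\C)$, and $g$ conjugates one monodromy group to the other. So $g$ preserves their set $\PP^1(\Q)$ of parabolic fixed points, and is therefore rational. It has positive determinant, so the family is modular. Hence $\omega\ne0$.

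Let $x$ be a local function with $dx^2=\omega$. It is unique up to $x\mapsto\pm x+\text{const}$, and $u=[x,\tau]/\omega$ is a rational function on~$B$. If $u$ were constant, then $\{\tau,x\}=-u$ would make $\tau$ a M\"obius transform of $x$ or of $\exp(\alpha x)$, for some constant~$\alpha$. The monodromy group of $\tau$ would then be solvable, which it is not. So $u$ is non-constant.

The same construction gives a non-constant function $u$ on each~$B_i$. Two isogenous generic points $b,\hat b$ are given by maps from a common curve. On that curve their period ratios differ locally by M\"obius transformations, which do not affect $\omega$ or~$u$. Thus $u(b)=u(\hat b)$, and this leaves finitely many possibilities for~$\hat b$.
\end{proof}

\begin{proposition}\label{P:proper}
If the family is not modular and $\ell$ is good, then $D$ and $D'$ have no common component.
\end{proposition}
\begin{proof}
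By symmetry, we may assume that $j$ does not factor through $X_0(\ell)$. Call two generic points $b,\hat b$ \emph{adjacent} if
\[
\Phi_\ell(j(b),j(\hat b))=\Phi_\ell(j'(b),j'(\hat b))=0 .
\]
A common component of $D$ and $D'$ would give two adjacent generic points. Let $\Sigma$ be their isogeny class, which is finite by Lemma~\ref{L:finite}. Consider the graph whose edges are the pairs $\{j(b),j(\hat b)\}$ with $b,\hat b\in\Sigma$ adjacent. It is a finite non-empty subgraph of the $\ell$-isogeny graph of non-CM curves over $\Omega$, which is a forest. So it has a vertex of degree one.

On the other hand, let $b,\hat b\in\Sigma$ be adjacent. By assumption $\Phi_\ell(j(b),Y)$ has no root in the field of definition of~$b$. So some automorphism $\rho$ of $\Omega/\C$ fixes $b$ and moves $j(\hat b)$. The point $\rho(\hat b)$ is also adjacent to~$b$. Thus every vertex has degree at least two, a contradiction.
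\end{proof}

\section{Intersections at the fixed points}\label{S:local}

We now bound $D\cdot D'$ from below. Throughout this section the family is not modular and $\ell$ is good, so all local intersection numbers are defined and non-negative. By $G$-invariance,
\begin{equation}\label{E:orbits}
\frac{D\cdot D'}{|G|}\ge\sum_z\frac{(D\cdot D')_z}{e_z},
\end{equation}
where $z$ runs over representatives of the $G$-orbits in $X\times X$ whose stabiliser has order $e_z>1$.

\subsection{A local inequality}
Fix such a point $z$ and write $e=e_z$. Its stabiliser acts on the two tangent lines by characters $\xi$ and $\xi^q$. We call $q\in(\Z/e\Z)^*$ the \emph{type} of~$z$, and put
\[
\Lambda_z=\{(a,a')\in\Z^2: a'\equiv qa\pmod e\}.
\]
By a \emph{branch} at $z$ we mean a holomorphic germ $(\C,0)\to(X\times X,z)$ with both coordinates non-constant. Its \emph{order} is the pair of ramification indices of these coordinates. A point $\tilde b$ mapping to $z$ with $e_b>1$ gives a branch of order $(a_b,a_b')\in\Lambda_z$.

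A \emph{chain} is a sequence of points $v_i=(r_i,r_i')\in\Lambda_z$, for $0\le i\le s+1$, such that
\[
v_0=(0,e),\qquad v_{s+1}=(e,0),\qquad r_{i+1}r_i'-r_ir_{i+1}'=e\quad(0\le i\le s),
\]
and such that the \emph{inner} points $v_1,\dots,v_s$ have positive coordinates. For each inner point we have $v_{i-1}+v_{i+1}=\beta_iv_i$ with $\beta_i$ a positive integer. Every point of $\Lambda_z$ in the positive quadrant is a non-negative integer combination of two consecutive~$v_i$.

The \emph{minimal chain} is the one given by the Hirzebruch--Jung algorithm \cite[\S2.6]{Fu}. In it all $\beta_i\ge2$, the $r_i$ increase strictly and the $r_i'$ decrease strictly. Its inner points satisfy $r_i+r_i'\le e$ and $\gcd(r_i,r_i')=1$.

Let $y$ be a real function on the quadrant which is linear on each cone spanned by consecutive points of a chain. Write $y_i=y(v_i)$, and define the \emph{energy} of $y$ by
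\[
\calE(y)=\sum_{i=1}^s(\beta_i-2)y_i^2+\sum_{i=0}^s(y_{i+1}-y_i)^2 .
\]
We call $y$ a \emph{test function} if $y_0=y_{s+1}=0$.

\begin{lemma}\label{L:local}
Suppose that near $z$ the divisor $D$ contains a sum of branches of orders $x_1,x_2,\dots$, and that $D'$ contains a sum of branches of orders $x_1',x_2',\dots$. Suppose that, for each ray from the origin, the $x_\nu$ on that ray have the same sum as the $x'_\nu$ on it. Then every test function $y$ satisfies
\[
\Bigl(\sum_\nu y(x_\nu)\Bigr)^2\le\calE(y)\,\frac{(D\cdot D')_z}{e}.
\]
\end{lemma}
\begin{proof}
The local equation of a branch of order $(a,a')$ has as its Newton polygon the segment from $(a',0)$ to $(0,a)$. So it meets a branch of order $(u,u')$ with multiplicity at least $\min(au',a'u)$. This minimum is homogeneous and superadditive in each of the two orders.

Write each $x_\nu$ as a non-negative combination of two consecutive points of the chain. Let $\mu_i$ be the total coefficient of $v_i$, for $1\le i\le s$. By hypothesis the $x'_\nu$ give the same vector~$\mu$. Hence
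\[
\frac{(D\cdot D')_z}{e}\ge\mu^{T}R\mu,\qquad\text{where }R_{ik}=R_{ki}=\frac{r_ir_k'}{e}\text{ for }i\le k.
\]

Let $I$ be the tridiagonal matrix with diagonal entries $\beta_i$ and adjacent entries $-1$. The recurrence for the $v_i$, together with $r_0=r'_{s+1}=0$, shows that $(IR)_{ik}=0$ for $i\ne k$. It also gives
\[
e(IR)_{kk}=(\beta_kr_k-r_{k-1})r_k'-r_kr_{k+1}'=r_{k+1}r_k'-r_kr_{k+1}'=e .
\]
Thus $R=I^{-1}$. The leading principal minors of $I$ are the positive numbers $r_{i+1}/r_1$, so $I$ is positive definite. Finally, $\sum_\nu y(x_\nu)=\sum_i\mu_iy_i$ and $\calE(y)=\sum_{i,k}I_{ik}y_iy_k$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

A point $b$ of one of the $B_i$ with $e_b=e$ gives a $G$-orbit of $|G|/e$ branches of~$C$, one through each point of an orbit in $X\times X$. The same count applies to the branches of $D$ and $D'$ constructed from it below. We may therefore count branches at one representative of each orbit.

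\subsection{The elliptic points}
Put
\[
W_2=\frac{p+1}4,\qquad W_3=\frac{11(p+1)}{36}.
\]

\begin{proposition}\label{P:elliptic}
For $e=2,3$, the orbits with $e_z=e$ contribute at least $n^2k_e(\ell)^2\chi_e^2/W_e$ to the sum in~\eqref{E:orbits}.
\end{proposition}
\begin{proof}
We first match the branches. Let $b$ be a point of some $B_i$ with $e_b=e$, and suppose that it gives a branch at $(x,x')$ with stabiliser~$H$. The elliptic curves underlying $x$ and $x'$ have complex multiplication by $\calO=\Z[i]$ or $\Z[\zeta_3]$, and their subgroups of order $M$ are $\calO$-stable. Their bases identify $\calO/p\calO$ with the matrix algebra generated by a lift of~$H$. These two identifications agree up to complex conjugation.

An ideal $(\alpha)$ of norm $\ell$ gives an element $g_\alpha\in G$ which centralises $H$ and is well defined modulo~$H$. The correspondence $T_\ell$ contains the graph of a local isomorphism taking $x$ to $g_\alpha x$. Since $g_{\bar\alpha}=g_\alpha^{-1}$, it also contains, as $(\alpha)$ varies, graphs taking $x'$ to $g_\alpha^{-1}x'$. So each of the $k_e(\ell)$ ideals gives a branch of $D$ at $(g_\alpha x,x')$ and a branch of $D'$ at $(x,g_\alpha^{-1}x')$. Both have order $(a_b,a_b')$, and the two points lie in the same $G$-orbit. These branches therefore satisfy the hypothesis of Lemma~\ref{L:local}.

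Next we count the orbits. The curve $X_0(M)$ has at most one elliptic point of order~$e$, so the orbits with $e_z=e$ are represented by the points $(x,gx)$ with $g\in N_G(H)/H$. Here $N_G(H)$ is the normaliser of a Cartan subgroup of order $p\pm1$, which is not contained in $\PSL_2(\F_p)$. The Cartan subgroup gives type $1$ and its other coset gives type~$-1$. Each coset accounts for at most $(p+1)/(2e)$ orbits in a given half.

We use the following test functions on the minimal chains.
\[
\begin{array}{c|c|c|c|c|c|c}
e&q&\text{orbits, at most}&\text{inner points}&\beta_i&y_i&\calE(y)\\ \hline
2&1&(p+1)/2&(1,1)&2&1/2&1/2\\
3&1&(p+1)/6&(1,1)&3&2/3&4/3\\
3&-1&(p+1)/6&(1,2),\ (2,1)&2,\ 2&1/2,\ 1/2&1/2
\end{array}
\]
In each case $y(a,a')\ge\max(0,1-(a+a')/(2e))$ at every point of $\Lambda_z$ with positive coordinates. So the values of $y$ on all our branches sum to at least $nk_e(\ell)\chi_e$, while the energies sum to at most~$W_e$. Now apply Lemma~\ref{L:local} at each orbit, and the Cauchy--Schwarz inequality across the orbits.
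\end{proof}

\subsection{The cusps}\label{S:cusps}
For an integer $N$, let $P_N$ be the finite set of ordered pairs $(r,r')$ of coprime positive integers such that
\[
m(r,r'):=\Bigl\lfloor\frac{N-r-r'}{rr'}\Bigr\rfloor\ge1 .
\]
Given a subset $P\subseteq P_N$, let $S$ be the sum of $m$ over~$P$. For $\ell=2,3$, let $S_\ell$ be the part of this sum coming from pairs with $\ord_\ell(rr')=1$, and let $n_\ell$ be the number of other pairs in~$P$. Define
\begin{equation}\label{E:w}
\begin{aligned}
w_2(P)&=\frac{N-1}9+\frac{S_2}4+\frac{S-S_2}9+\frac{n_2}{18},\\
w_3(P)&=\frac{5(N-1)}{32}+\frac{S_3}4+\frac{S-S_3}{16}+\frac{n_3}8,\\
w_\ell(P)&=\frac{N-1+S}4\qquad(\ell\ge5).
\end{aligned}
\end{equation}
Let $P_p^\pm\subset P_p$ consist of the pairs with $\bigl(\frac{rr'}p\bigr)=\pm1$, and put $w_\ell=\max(w_\ell(P_p^+),w_\ell(P_p^-))$. It follows directly from the definitions that
\begin{equation}\label{E:compare}
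w_3\le w_5\le\min\bigl(\tfrac94w_2,\,4w_3\bigr),\qquad w_\ell\le w_\ell(P_N)\quad\text{for all }N\ge p .
\end{equation}

\begin{proposition}\label{P:cusps}
The orbits with $e_z=p$ contribute at least $n^2\chi_p^2/(c^2w_\ell)$ to the sum in~\eqref{E:orbits}.
\end{proposition}
\begin{proof}
\emph{Step 1: the orbits.}
Let $U\subset G$ have order~$p$. The points of $X$ which are fixed by $U$ and lie above a given cusp of $X_0(M)$ form a torsor under $N_G(U)/U\cong\F_p^*$. An element $\alpha\in\F_p^*$ raises the tangent character to the power $\alpha$, and it preserves the components of $X$ exactly when it is a square. So an orbit with $e_z=p$ is determined by its type and by the pair of cusps of $X_0(M)$ below it. Moreover, in a given half and above a given pair of cusps, the types which occur form one coset of the squares in $\F_p^*$.

\emph{Step 2: the branches.}
Near a cusp, $T_\ell$ has two branches. In suitable local parameters they are $u\mapsto u^\ell$ and $u^\ell\mapsto u$. Both are stable under the stabiliser of the cusp. Since $M$ is squarefree, neither changes the underlying cusp of $X_0(M)$.

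Let $b$ be a point of some $B_i$ with $e_b=p$, and write $(a,a')=(a_b,a_b')$. The first branch of $T_\ell$ gives a branch of $D$ of order $(\ell a,a')$. The second gives one branch of order $(a,\ell a')$ if $\ell\nmid a$, and $\ell$ branches of order $(a/\ell,a')$ if $\ell\mid a$. Thus, summing along rays, $b$ contributes to $D$
\[
(\ell a,a')\ \text{ at a point of type }a'/(\ell a),\qquad
(a,\ell a')\ \text{ at a point of type }\ell a'/a .
\]
Exchanging the roles of the two factors shows that it contributes the same to~$D'$. By Step~1, the hypothesis of Lemma~\ref{L:local} holds.

\emph{Step 3: the test functions.}
Put $\lambda=1/(2\ell+2)$. At each $z$ with $e_z=p$, define a piecewise linear function $h$ on the minimal chain as follows. Set $h(v_0)=h(v_{s+1})=\lambda$, and at an inner point set
\[
h(r,r')=\begin{cases}
1/(\ell+1)&\text{if $\ell\le3$, $(r,r')\in P_p$ and $\ord_\ell(rr')\ne1$,}\\
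1/2&\text{otherwise.}
\end{cases}
\]
If $\ell=3$, we then insert $v_0+v_1$ and $v_s+v_{s+1}$ into the chain, and increase $h$ by $1/8$ at these two points. In all cases
\[
y(u,u')=h(u,u')-\lambda(u+u')/p
\]
is a non-negative test function.

Let $x=(u,u')\in\Lambda_z$ have positive coordinates. Its expression in the minimal chain involves an inner point, so $h(x)\ge1/(\ell+1)$. We claim that $h(x)\ge1/2$ if $\ord_\ell(uu')=1$. This is clear if $\ell\ge5$, or if $x$ is an inner point of the minimal chain. It is also clear if $\ell\le3$ and the coefficients of the inner points in $x$ sum to at least~$2$. The remaining points are $v_1+kv_0$ and $v_s+kv_{s+1}$ with $k\ge1$. There $h\ge\frac13+\frac16$ if $\ell=2$, and $h\ge\frac14+\frac18+\frac18$ if $\ell=3$. This proves the claim.

It follows that $h(\ell a,a')+h(a,\ell a')\ge1$, where each term is evaluated at the appropriate point~$z$. Indeed, if $\ell\nmid aa'$ then both terms are at least $1/2$. Otherwise one argument is $\ell$ times a lattice point, and the sum is at least $\ell/(\ell+1)+1/(\ell+1)$. Consequently
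\[
y(\ell a,a')+y(a,\ell a')\ge1-\frac{a+a'}{2p}.
\]
So the values of $y$ on all our branches sum to at least $n\chi_p$.

\emph{Step 4: the energies.}
At an inner point $v_i=(r,r')$ of the minimal chain we have
\[
\beta_irr'=r(r'_{i-1}+r'_{i+1})=p+r_{i-1}r'+rr'_{i+1}\le p+(r-1)r'+r(r'-1).
\]
Hence $\beta_i-2\le m(r,r')$ with $N=p$, and $\beta_i=2$ unless $v_i\in P_p$.

Consider first the functions $h$ and $y$ before any points are inserted. A linear function satisfies the recurrence of the chain, so it is orthogonal to every test function for the quadratic form~$\calE$. This form is non-negative on the minimal chain, so $\calE(y)\le\calE(h)$. Write $h_i=h(v_i)$. As $\lambda\le h_i\le1/2$, we obtain
\[
\calE(y)\le2\bigl(\tfrac12-\lambda\bigr)^2+\sum_{v_i\in P_p}\Bigl(m(v_i)\,h_i^2+2\bigl(\tfrac12-h_i\bigr)^2\Bigr).
\]
Inserting a point between two consecutive ones gives it $\beta=1$ and adds $1$ to the $\beta$ of each inner neighbour. If a test function is then increased by $\eta$ at the new point, its energy increases by~$\eta^2$. So for $\ell=3$ we must add $2/64$ to the last bound.

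A pair $(r,r')\in P_p$ lies in $\Lambda_z$ only for the type $r'/r$. Summing over the $(p-1)/2$ types in a coset of the squares therefore gives at most $w_\ell(P_p^\pm)$. There are $c^2$ pairs of cusps, so the total energy is at most $c^2w_\ell$. We conclude as in Proposition~\ref{P:elliptic}.
\end{proof}

Combining Propositions~\ref{P:hodge}, \ref{P:elliptic} and~\ref{P:cusps} with \eqref{E:orbits} gives the inequality on which our main results rest. It holds for a base of any genus.

\begin{theorem}\label{T:key}
For a non-modular family of level $M$ and a good prime $\ell$,
\[
\frac{k_2(\ell)^2\chi_2^2}{W_2}+\frac{k_3(\ell)^2\chi_3^2}{W_3}+\frac{\chi_p^2}{c^2w_\ell}\le\Bigl(\frac{(\ell+1)t}{\psi}\Bigr)^2 .
\]
\end{theorem}

\section{Families of genus zero and one}\label{S:proof}

In this section we compare Theorem~\ref{T:key} with Lemma~\ref{L:RH}.

\subsection{A numerical estimate}
Put
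\[
F(p)=\frac32\sqrt{p+1+w_2}+2\sqrt{\frac{11(p+1)}9+w_3}.
\]

\begin{lemma}\label{L:numbers}
For every prime $p\ge67$ we have $F(p)<\Theta(p)$.
\end{lemma}
\begin{proof}
The following values come directly from the definitions in \S\ref{S:cusps}. The last two columns are rounded up.
\[
\begin{array}{c|r|rr|rr|rr}
P&S&S_2&n_2&S_3&n_3&w_2(P)&w_3(P)\\ \hline
P_{67}^+&255&90&41&72&39&51&45\\
P_{67}^-&250&92&36&76&38&50&45\\
P_{71}^+&427&156&47&136&43&80&69\\
P_{71}^-&124&42&40&22&46&30&29\\
P_{73}&577&206&89&170&91&106&91\\
P_{89}&761&270&117&220&121&139&118\\
P_{113}&1071&384&155&316&163&194&165
\end{array}
\]
Using \eqref{E:compare} and the fact that $\Theta$ is increasing, we deduce the following bounds.
\[
\begin{array}{c|ccccc}
p&67&71&73&79\le p\le89&97\le p\le113\\ \hline
F(p)<&39.1&43.6&47.1&53.0&61.3\\
\Theta(p)>&41.5&45.6&47.6&54.0&74.6
\end{array}
\]

Now let $p\ge127$. For $P=P_p$ we have
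\[
S\le p\sum_{r\le p}\frac{1+\log(p/r)}r\le p\bigl(1+2\log p+\tfrac12\log^2p\bigr).
\]
So $w_2$ and $w_3$ are at most $(p+S)/4\le p(2+\log p)^2/8$, and
\[
\frac{F(p)}{\sqrt p}\le\frac72\sqrt{1.24+\frac{(2+\log p)^2}8}<\frac{p-7}{12}<\frac{\Theta(p)}{\sqrt p}.
\]
For the middle inequality, note that at $p=127$ the left side is less than $9.4$ and the right side is $10$, and that the right side grows faster.
\end{proof}

\subsection{Every family is modular}
When both curves of a family have a $2$-isogeny or a $3$-isogeny, the corresponding prime is not good. This is the reason for allowing the levels $M=2,3,6$.

\begin{proposition}\label{P:modular}
If $p\ge67$, then every family of level $1$ over a curve $B$ of genus at most $1$ is modular.
\end{proposition}
\begin{proof}
Suppose not. Let $M$ be the product of those $\ell\in\{2,3\}$ for which both $j$ and $j'$ factor through $X_0(\ell)$. Then $j$ and $j'$ factor through $X_0(M)$. Since $X_M$ is the normalisation of $X_1\times_{X(1)}X_0(M)$, the family lifts to level~$M$. We work with this lift. By Lemmas~\ref{L:RH} and~\ref{L:numbers}, we will have a contradiction once we show that
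\begin{equation}\label{E:goal}
\chi_2+\chi_3+\chi_p\le F(p)\,t .
\end{equation}
The curves $X_0(26)$, $X_0(39)$ and $X_0(30)$ have genus $2$, $3$ and $3$, so $B$ dominates none of them. Hence $13$ is good if $M=2$ or $3$, and $5$ is good if $M=6$. We apply Theorem~\ref{T:key} in four cases.

(a) Suppose $M=1$, so that $2$ and $3$ are good. The cases $\ell=2$ and $\ell=3$, with the Cauchy--Schwarz inequality, give
\[
\chi_2+\tfrac12\chi_p\le3t\sqrt{W_2+w_2/4},\qquad
\chi_3+\tfrac12\chi_p\le4t\sqrt{W_3+w_3/4}.
\]
Their sum is exactly \eqref{E:goal}.

(b) Suppose $M=2$. Then $\chi_3=0$, because $X_0(2)$ has no elliptic point of order~$3$. Put $u=\sqrt{p+1}$. The cases $\ell=13$ and $\ell=3$ give $\chi_2\le\frac76ut$ and $\chi_p\le\frac83\sqrt{w_3}\,t$. By \eqref{E:compare} we have $\sqrt{w_2}\ge\frac23\sqrt{w_3}$. Hence, by Cauchy--Schwarz,
\[
F(p)\ge\frac32\cdot\frac{3u+4\sqrt{w_2}}5+2\cdot\frac{7u+24\sqrt{w_3}}{25}\ge1.46\,u+2.72\sqrt{w_3},
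\]
and \eqref{E:goal} follows.

(c) Suppose $M=3$. Then $\chi_2=0$. The cases $\ell=2$ and $\ell=13$ give $\chi_p\le\frac32\sqrt{w_2}\,t$ and $\chi_3\le\frac74\sqrt{W_3}\,t$. These are bounded by the first and second terms of $F(p)\,t$ respectively.

(d) Suppose $M=6$. Then $\chi_2=\chi_3=0$. The case $\ell=5$ and \eqref{E:compare} give
\[
\chi_p\le2\sqrt{w_5}\,t\le\bigl(\tfrac32\sqrt{w_2}+2\sqrt{w_3}\bigr)t\le F(p)\,t. \qedhere
\]
\end{proof}

\subsection{Proof of the geometric theorems}
We use the following consequence of the classification of congruence subgroups of small genus \cite{CP}:
\begin{equation}\label{E:genus}
\text{if $p\ge23$ and $H\subsetneq\PSL_2(\F_p)$, then $X(p)/H$ has genus at least $2$.}
\end{equation}
Recall also that no proper subgroup of $\SL_2(\F_p)$ maps onto $\PSL_2(\F_p)$. The next lemma is standard; compare \cite[\S2]{CF}.

\begin{lemma}\label{L:schur}
Let $p\ge5$. Let $E,E'$ be non-CM elliptic curves over a field $K$ of characteristic zero which are isogenous over~$\Kbar$. If the image of Galois on $E[p]$ contains $\SL_2(\F_p)$, then every isomorphism of Galois modules $\phi:E[p]\to E'[p]$ is trivial.
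\end{lemma}
\begin{proof}
Let $\theta$ generate $\operatorname{Hom}_{\Kbar}(E,E')\cong\Z$. Galois acts on $\theta$ through a character $\varepsilon$ of order at most~$2$. The kernel of $\theta$ is cyclic and Galois-stable, so its order is prime to~$p$. Galois acts by conjugation on the automorphism $\theta^{-1}\phi$ of $E[p]$ through the same character~$\varepsilon$. As $\SL_2(\F_p)$ is perfect, it centralises $\theta^{-1}\phi$, which is therefore a scalar. Hence $\varepsilon=1$, so $\theta$ is defined over $K$, and $\phi$ is induced by a multiple of~$\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\phi:E[p]\to E'[p]$ be an isomorphism. We may assume that $k$ is finitely generated, and embed it in~$\C$. Since $j(E)$ is non-constant, \eqref{E:genus} shows that the image of Galois on $E[p]$ over $\C(B)$ is $\SL_2(\F_p)$. The same then holds for $E'$, so $E'$ is also non-isotrivial.

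Let $\widetilde B\to B_\C$ be the cover which parametrizes bases $\beta$ of $E[p]$ up to scalars. The maps $\beta\mapsto(E,\beta)$ and $\beta\mapsto(E',\phi\beta)$ define a family of level~$1$. It is modular by Proposition~\ref{P:modular}, so $E$ and $E'$ are geometrically isogenous. Lemma~\ref{L:schur} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:surface}]
A fibre of $j$ or $j'$ on $Z^\pm(p)$ is birational to $X(p)/H$, where $H$ has order $1$, $2$, $3$ or~$p$. By \eqref{E:genus} it has genus at least~$2$. So if $B$ is the normalisation of a curve of genus at most~$1$, then $j$ and $j'$ are non-constant on~$B$. The normalisation of the preimage of this curve in $X_1\times X_1$ is then a family of level $1$ over~$B$. By Proposition~\ref{P:modular}, $\Phi_m(j,j')=0$ for some~$m$.

Thus $B$ dominates $X_0(m)$, and $p\nmid m$ by \eqref{E:genus}. Transporting bases by the $m$-isogeny turns $f$ into a second equivariant lift $f'':\widetilde B\to X_1$ of~$j'$. On each component of $\widetilde B$, the maps $f'$ and $f''$ differ by an element of $G$ which centralises the stabiliser of that component. By \eqref{E:genus} this stabiliser is $\PSL_2(\F_p)$, whose centraliser in $G$ is trivial. So $f'=f''$, and our curve is the Hecke curve of degree~$m$.
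\end{proof}

\section{Consequences for the Frey--Mazur conjecture}\label{S:FM}

Throughout this section we assume the weak Bombieri--Lang conjecture. A quasi-projective variety is \emph{geometrically mordellic} if all its positive-dimensional subvarieties over $\overline{\Q}$, including itself, are of general type. We use the following results; for the form in which (A) and (B) are stated, see \cite[\S2]{Tu}.
\begin{itemize}
\item[(A)] Under our assumption, if $V$ is a geometrically mordellic variety over a number field $k$, then $\#V(L)$ is bounded in terms of $V$ and $[L:k]$ for finite extensions $L/k$ (\cite[Theorem~1.7]{AV}, with \cite{Ab}).
\item[(B)] The moduli space $\mathcal A_g(N)$ of principally polarised abelian varieties with symplectic level $N$ structure is geometrically mordellic for $N>12g$ (\cite{Br}).
\item[(C)] The surfaces $Z^\pm(p)$ are of general type for $p\ge13$ (\cite{He,KS}).
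\item[(D)] Under our assumption, the mod~$p$ image of a non-CM elliptic curve over a number field $K$ contains $\SL_2(\F_p)$ once $p$ is large in terms of $[K:\Q]$ (\cite[Theorem~1.3]{Tu}).
\end{itemize}

We first dispose of very large primes. The proof follows \cite{Tu}, with abelian fourfolds in place of abelian surfaces.

\begin{proposition}\label{P:large}
Let $E$ and $E'$ be $p$-congruent curves over a number field $K$ which are not $\Kbar$-isogenous. Then $p$ is bounded in terms of $[K:\Q]$.
\end{proposition}
\begin{proof}
We may assume that $p>53$. Let $\phi:E[p]\to E'[p]$ be an isomorphism which raises the Weil pairing to the power~$\delta$. The equation $\delta(x^2+y^2)=-1$ has at least $p-1$ solutions in $\F_p^2$. Each gives a different Galois-equivariant isomorphism
\[
\alpha:E[p]^2\to E'[p]^2,\qquad(P,Q)\mapsto\bigl(\phi(xP+yQ),\,\phi(-yP+xQ)\bigr),
\]
which inverts the product Weil pairings. The graph of $\alpha$ is thus a maximal isotropic subgroup of $(E^2\times E'^2)[p]$. The quotient $A_\alpha$ of $E^2\times E'^2$ by this graph is a principally polarised abelian variety over~$K$.

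Both $E^2$ and $E'^2$ embed in $A_\alpha$. As $E$ and $E'$ are not $\Kbar$-isogenous, their images are the two isotypic components. So a polarised isomorphism $A_\alpha\to A_{\alpha'}$ over $\Kbar$ restricts to automorphisms $u$ of $E^2$ and $u'$ of $E'^2$. These preserve the product polarisations and satisfy $\alpha'u=u'\alpha$. There are at most $72$ choices for each of $u$ and~$u'$. Hence the $A_\alpha$ fall into at least $(p-1)/72^2$ isomorphism classes over~$\Kbar$.

Every $A_\alpha$ has a symplectic level $53$ structure over $L=K(E[53],E'[53])$, and $[L:\Q]$ is bounded in terms of $[K:\Q]$. By (A) and (B), so is $\#\mathcal A_4(53)(L)$. This bounds~$p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:arith}]
We begin with (2). By Proposition~\ref{P:large} we may fix the prime $p\ge67$. Let $V^\pm$ be the open subset of $Z^\pm(p)$ obtained by removing the Hecke curves of degree $m\le49$. Since $X_0(m)$ has genus at least $2$ for $m>49$, Theorem~\ref{T:surface} shows that every curve on $V^\pm$ has genus at least~$2$. Together with (C), this says that $V^\pm$ is geometrically mordellic. A congruence between curves which are not $\Kbar$-isogenous gives a point of $V^+(K)$ or $V^-(K)$, and this point determines the two $j$-invariants. So (2) follows from~(A).

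For (1), it remains to consider curves which are isogenous over $\Kbar$ but not over~$K$. Only finitely many CM $j$-invariants lie in $K$, so we may assume that the curves are non-CM. By Lemma~\ref{L:schur}, their common mod~$p$ image does not contain $\SL_2(\F_p)$. By (D), there are finitely many possibilities for~$p$. For each of these, $E$ and $E'$ both give $K(\zeta_p)$-points on curves $X(p)/H$ with $H\subsetneq\PSL_2(\F_p)$. By \eqref{E:genus} and Faltings's theorem, there are finitely many such points.
\end{proof}

\end{document}
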